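\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\et}{\chi_{\mathrm{top}}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\NS}{NS}
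\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}
\title[Kuranishi spaces on $S^6$]
{Complex structures on $S^6$ with any number of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $n\geq0$, the standard six-sphere has a complex structure whose Kuranishi space is smooth of dimension exactly $n$. In particular, $S^6$ has rigid complex structures. We find infinitely many of them in a single deformation class. We also find complex structures on $S^6$ whose Kuranishi space is a node, is nowhere reduced, or has arbitrarily many irreducible components.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{int}

In this paper we compute the Kuranishi space $\Def(X)$, as a possibly nonreduced analytic germ, for two classes of complex structures $X$ on $S^6$. The original examples of Alp\"oge--Claude \cite{AC,Engel} depend on one parameter. Viaclovsky constructed examples with $\dim\Def(X)\geq2$ in \cite[Theorem~1.1]{Via}, and examples with $\dim\Def(X)\geq8m-8$, for any $m\geq12$, in \cite[Theorem~1.1]{Combs}. Those theorems give lower bounds. Here we show that every dimension occurs, including zero, and that deformations can be obstructed.

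Each example starts from a compact threefold $Y$ with $\pi_1(Y)=\ZZ$ and an elliptic curve $C$ which generates $H_2(Y,\ZZ)$. We remove $C$ and glue in a Hopf surface. The gluing depends on a jet of a surface through $C$. We prove that deforming the resulting threefold $X$ amounts to deforming $Y$ together with $C$ and this jet. The jet can supply new parameters, and it can also impose equations on the parameters of $Y$.

We use two kinds of $Y$. The first comes from an automorphism of a K3 surface and has one modulus and one vector field. At special values of the modulus, $C$ carries an $N$-dimensional space of jets. A nonzero jet prevents the modulus from varying, and the vector field absorbs one of the $N$ new parameters. For $N=1$ the result is rigid. The second kind is an explicit torus fibration over $\PP^1$, depending on a degree $d$, with $C$ in a smooth fiber.

The Kuranishi spaces are listed in \eqref{table}. There $1\leq N\leq40$ and $q\geq2$, the variables $p$ and $\eta$ are polynomials of degree less than $q$ without constant term, and all germs are taken at the origin.
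\begin{align}\label{table}
\begin{array}{c|c|c}
 Y&\text{choice}&\Def(X)\\\hline
 \text{K3 type}&\text{zero jet}&\{\epsilon c_1=\dots=\epsilon c_N=0\}\subset\CC^{N+1}\\
 \text{K3 type}&\text{nonzero jet}&\CC^{N-1}\\
 \text{torus type}&d=2&\CC^{20}\times\{\eta(x)^2\equiv0\bmod x^{q+1}\}\\
 \text{torus type}&d=q&\CC^{7q+5}\times\{p(\eta(x))\eta'(x)\equiv0\bmod x^q\}
\end{array}
\end{align}

Write $\Theta_X$ for the holomorphic tangent sheaf. Two manifolds are in the same deformation class if a finite chain of proper holomorphic submersions over connected bases joins them.

\begin{theorem}\label{main}
The following statements hold for complex structures $X$ on the standard $S^6$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every integer $n\geq0$ there is an $X$ for which $\Def(X)$ is smooth of dimension $n$. If $n\leq39$, it can be chosen with algebraic dimension zero and with $H^0(X,\Theta_X)=0$.
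\item One deformation class contains infinitely many pairwise nonbiholomorphic $X$ with $H^0(X,\Theta_X)=H^1(X,\Theta_X)=0$.
\item There is an $X$ with $\Def(X)\simeq\{z_1z_2=0\}\subset\CC^2$. There is another with the nowhere reduced Kuranishi space $\{z_1^2=0\}\subset\CC^{21}$.
\item For every $m$ there is an $X$ for which $\Def(X)$ has at least $m$ irreducible components of pairwise different dimensions.
\item The dimension of $\Def(X)$ is unbounded among those $X$ which have algebraic dimension zero.
\end{enumerate}
\end{theorem}

We are not aware of an earlier rigid or obstructed complex structure on $S^6$. We do not know whether every singularity type occurs, in the sense of Vakil \cite{Vakil}.

The threefolds are built in Sections~\ref{hopf} and~\ref{input}, and Section~\ref{top} identifies them with $S^6$. Section~\ref{comp} compares the deformations of $X$ and $Y$. The Kuranishi spaces are computed in Section~\ref{kur}.

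\subsection{Statement}
The replacement of an elliptic curve by a Hopf surface is due to Tsuji \cite{Tsuji}. Viaclovsky \cite{K3} extended it to elliptic curves with flat normal bundle and named it a Hopf transformation. He applied it to a threefold built from a K3 automorphism, obtained complex structures on $S^6$ of algebraic dimension zero, and left their small deformations for future work. We use his quotient construction, and Section~\ref{hopf} is a version of his transformation in which jets are allowed. We need a K3 automorphism with additional properties, and find one by McMullen's methods \cite{McS,McM}.

Our torus fibrations perturb the twistor families of tori which go back to Blanchard \cite{Bl}. The idea of using twistor conics to create parameters on $S^6$ comes from \cite{Combs}. The singular fibers are the Mumford fibers of \cite{Engel,Via,Wang}. Dolbeault complexes with logarithmic growth were studied by Harris--Phong \cite{HP}.

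\subsection{Other related work}
Further torus fibrations on $S^6$ are constructed in \cite{LR,Log}, and \cite{Log} asks for the Kuranishi dimension of its examples. We do not treat those examples. Remark~\ref{sharp} shows that the lower bound in \cite{Via} is an equality for the central member of that family.

\section{Hopf transformations with weights}\label{hopf}

Put $\ee(s)=\exp(2\pi is)$. Fix $a,b,\tau\in\CC$ with $\Imag\tau>0$, and define real numbers $\ell_j,\nu_j$ by $a=\ell_1+\nu_1\tau$ and $b=\ell_2+\nu_2\tau$. We always assume
\begin{align}\label{pos}
 \ell_1>0,\qquad\ell_2>0,\qquad\ell_1+\ell_2>1.
\end{align}
Use coordinates $(x,y,u)$ on $\CC^2\times\CC/\ZZ$. Give $x^iy^j$ the weight $i\ell_1+j\ell_2$, and let $I_\mu$ be the ideal generated by the monomials of weight at least $\mu$. Set
\begin{align*}
 F_0(x,y,u)=(\ee(a)x,\ee(b)y,u+\tau).
\end{align*}

Let $C$ be an elliptic curve in a compact complex threefold $Y$. An \emph{adapted chart} presents a neighborhood of $C$ as a neighborhood of the annulus $\{x=y=0,\ 0\leq\Imag u\leq\Imag\tau\}$ with its two ends identified by a map $F$. We require $F$ to be biholomorphic near $\{x=y=0\}$ and to satisfy
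\begin{align}\label{adapt}
 F-F_0\in I_{\ell_1+10}\times I_{\ell_2+10}\times I_{10}.
\end{align}
Then $F$ preserves each $I_\mu$, so these ideals are defined on $Y$.

Consider first the model $F=F_0$. The functions
\begin{align}\label{zw}
 z_1=x\,\ee(-au/\tau),\qquad z_2=y\,\ee(-bu/\tau),\qquad w=\ee(u/\tau)
\end{align}
are invariant under $F_0$. The substitution $u\mapsto u+1$ acts on them by
\begin{align}\label{gamma}
 \gamma=\diag\bigl(\ee(-a/\tau),\ee(-b/\tau),\ee(1/\tau)\bigr).
\end{align}
The three entries have absolute values $\varrho^{-\ell_1},\varrho^{-\ell_2},\varrho$, with $\varrho>1$. Thus $W=((\CC^2\setminus0)\times\CC)/\langle\gamma\rangle$ is a line bundle over the Hopf surface $H=\{w=0\}$, and \eqref{zw} identifies the complement of $C$ in the model with $W\setminus H$.

Near the annulus, put
\begin{align}\label{metric}
 r=|x|^{1/\ell_1}+|y|^{1/\ell_2},\qquad
 \mathbf g=r^{-2\ell_1}|dx|^2+r^{-2\ell_2}|dy|^2+|du|^2.
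\end{align}
We use $r$ and $\mathbf g$ only up to bounded factors, indicated by $\asymp$. In this sense they are defined on a punctured neighborhood of $C$, both in $Y$ and in the model. Call a collection of holomorphic charts \emph{uniform} if their images are balls of a fixed radius on which $\mathbf g$ is uniformly comparable to the Euclidean metric. By the Cauchy estimates, each derivative of the transition maps between uniform charts is uniformly bounded on smaller balls.

Near the points with $r=r_0$, the functions $(x/r_0^{\ell_1},y/r_0^{\ell_2},u)$ give uniform charts. In the model, so do $(z_1,z_2,\log w)$, for $z$ in a compact subset of $\CC^2\setminus0$. Indeed,
\begin{align*}
 du=\frac{\tau}{2\pi i}\frac{dw}{w},\qquad
 dx=\ee(au/\tau)\Bigl(dz_1+az_1\frac{dw}{w}\Bigr),
\end{align*}
and $|\ee(au/\tau)|\asymp|w|^{\ell_1}$ on the annulus. The same calculation applies to $y$, so $r\asymp|w|$ and $\mathbf g\asymp|dz|^2+|dw/w|^2$.

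\begin{proposition}\label{surgery}
An adapted chart gives a compact complex threefold $X$ containing $H$, with normal bundle $W$, such that $X\setminus H\simeq Y\setminus C$. In holomorphic coordinates $(z',w')$ on $X$ with $H=\{w'=0\}$, we have locally
\begin{align}\label{cyl}
 r\asymp|w'|,\qquad\mathbf g\asymp|dz'|^2+|dw'/w'|^2.
\end{align}
If $Y$, the adapted chart, and $a,b,\tau$ depend holomorphically on a parameter, then so does $X$.
\end{proposition}

\begin{proof}
Fix a smooth function $\chi$ on $\RR$ which is zero near $0$ and one near $1$, and put
\begin{align*}
 \Psi=\id+\chi(\Imag u/\Imag\tau)\,(F\circ F_0^{-1}-\id).
\end{align*}
Near $\Imag u=0$ we have $\Psi F_0=F\Psi$. The map $\Psi$ fixes the annulus, and its derivative there is unipotent by \eqref{adapt}. It therefore induces a diffeomorphism from a neighborhood of $C$ in the model to a neighborhood of $C$ in $Y$. We use it to glue a neighborhood of $H$ in $W$ to $Y\setminus C$.

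By \eqref{adapt}, $\Psi-\id$ and all its derivatives are $O(r^{10})$ in uniform charts. The same holds for $J-J_0$, where $J$ is the pullback of the complex structure of $Y$ and $J_0$ is that of $W$. In the coordinates $(z,w)$, the $j$-th derivatives of $J-J_0$ are consequently $O(|w|^{9-j})$. Thus $J$ extends across $H$ with regularity $C^8$, and agrees with $J_0$ to order eight along $H$. Its Nijenhuis tensor vanishes by continuity. The Newlander--Nirenberg theorem with finite regularity \cite{NW} gives holomorphic coordinates of class at least $C^2$, and $H$ is a complex submanifold with its original complex structure.

If $w'$ is a holomorphic defining function of $H$, then $\partial w'/\partial w$ restricts to a holomorphic unit on $H$. This identifies the normal bundle with $W$. A $C^2$ change of coordinates which preserves $H$ changes $|w|$ and $|dz|^2+|dw/w|^2$ by bounded factors, which proves \eqref{cyl}.

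In a family, apply the same argument to the total space. By \eqref{zw}, derivatives with respect to the parameter introduce only powers of $\log|w|$ into the estimates. The extension is therefore still $C^8$.
\end{proof}

\section{The two kinds of threefolds}\label{input}

\subsection{The K3 surface and its automorphism}

Let $\Phi_{42}$ be the cyclotomic polynomial of order $42$, and put
\begin{align*}
 \Sigma(t)=t^{10}-t^6-t^5-t^4+1,\qquad\delta=\ee(19/42).
\end{align*}
The polynomial $\Sigma$ is the minimal polynomial of the Salem number $1.2163\ldots$, so it has two positive real roots and eight roots on the unit circle. We have $\Sigma(\pm1)=\mp1$ and $\Phi_{42}(\pm1)=1$. In terms of $s=t+t^{-1}$, the function $t^{-5}\Sigma(t)$ is $s^5-5s^3+4s-1$, which has discriminant $38569$. Hence $|\operatorname{disc}\Sigma|=38569^2$.

\begin{lemma}\label{k3}
There is a projective K3 surface $S$ with an automorphism $G$ such that:
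\begin{enumerate}[label=\textup{(\alph*)}]
\item $G^*$ has characteristic polynomial $\Sigma\Phi_{42}$ on $H^2(S,\ZZ)$ and acts by $\delta$ on $H^{2,0}(S)$;
\item $G$ has a fixed point $p_0$ with eigenvalues $\alpha,\beta$, where $|\alpha|<1$ and $\alpha\beta=\delta$;
\item $S$ contains a smooth rational curve $\Gamma$ which misses $p_0$.
\end{enumerate}
In particular, $1-G^*$ is invertible on $H^2(S,\ZZ)$, and $\delta$ is a simple eigenvalue.
\end{lemma}

\begin{proof}
We use the following theorem of Gross--McMullen \cite{GMc}. Suppose that $p\equiv q\bmod8$, and that an element of $SO_{p,q}(\RR)$ has an irreducible integral characteristic polynomial with values of absolute value one at $\pm1$. Then it preserves an even unimodular lattice.

This gives even unimodular lattices $L_1,L_2$, of signatures $(1,9)$ and $(2,10)$, with isometries whose characteristic polynomials are $\Sigma$ and $\Phi_{42}$. We arrange that the positive plane of $L_2\otimes\RR$ belongs to the eigenvalues $\delta^{\pm1}$. Let $\phi$ be the sum of the two isometries.

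Modulo $43$, the number $5$ is a simple root of both polynomials. By Hensel's lemma, the $43$-adic completion of $L_j$ has an orthogonal summand spanned by isotropic eigenvectors $e_j,e_j'$, with $e_j\cdot e_j'=1$ and with eigenvalues congruent to $5$ and $5^{-1}$. Change $L_1\oplus L_2$ only at the prime $43$, replacing the span of these four vectors by the span of
\begin{align*}
 e_1+e_2,\qquad43e_1,\qquad e_2',\qquad(e_1'-e_2')/43.
\end{align*}
The new lattice $L$ is even, unimodular, $\phi$-invariant, and of signature $(3,19)$. By surjectivity of the period map, it is the second cohomology of a K3 surface $S$ for which $H^{2,0}$ is the $\delta$-eigenspace. Irreducibility of $\Phi_{42}$ gives $\NS(S)=L\cap(L_1\otimes\QQ)$. This lattice has signature $(1,9)$ and discriminant group $(\ZZ/43)^2$.

The space $\NS(S)\otimes\RR$ is an orthogonal sum of five invariant planes. One of them, $\Pi$, is indefinite, and the others are negative definite. We claim that no class $v\in\NS(S)$ with $v^2=-2$ is orthogonal to a positive vector of $\Pi$. Otherwise its five components have squares $-2s_j$, with $s_j\geq0$ and $\sum s_j=1$. In a basis of eigenvectors, the Gram determinant of $v,\phi v,\dots,\phi^9v$ is seen to have absolute value $|\operatorname{disc}\Sigma|\prod s_j^2$. It is a nonzero multiple of $43^2$, because $\Sigma$ is irreducible. This gives the contradiction
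\begin{align*}
 43\leq38569\prod s_j\leq38569/5^5<13.
\end{align*}
Hence a component of the positive cone of $\Pi$ lies in one Weyl chamber, and $\phi$ preserves that chamber. We choose the marking so that it is the ample cone. The Torelli theorem then gives $G$ with $G^*=\phi$, proving (a).

Since $1$ is not an eigenvalue of $G^*$, the fixed points are isolated. The Lefschetz number is $2+0-1=1$, so there is a single fixed point $p_0$, and it is nondegenerate. The holomorphic Lefschetz formula reads $1+\delta^{-1}=(1-\alpha-\beta+\delta)^{-1}$. Equivalently,
\begin{align*}
 \alpha+\beta=\ee(19/84)\,(s-s^{-1}),\qquad s=2\cos(19\pi/42)\in(0,0.3).
\end{align*}
Thus $|\alpha+\beta|>2$, which proves (b).

An indefinite even lattice has a unimodular hyperbolic plane as an orthogonal summand if its rank exceeds the number of generators of its discriminant group by at least three \cite[Corollary~1.13.5]{Nik}. Applying this first to $\NS(S)$ and then to the complement of a root in that plane, we find two orthogonal roots. Take a general class of positive square orthogonal to both, and move it into the nef cone by the Weyl group and a sign. The roots orthogonal to it form a system $A_1\oplus A_1$, whose simple roots are the classes of two disjoint smooth rational curves. One of these curves misses $p_0$.
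\end{proof}

\subsection{Threefolds of K3 type}\label{k3type}

We recall the quotient construction of \cite[Section~2]{K3}. Since $1-G^*$ is invertible, there is a line bundle $M$ with a homomorphism $\varphi:G^*M\to M$ whose divisor is $\Gamma$. Normalize it by $\varphi(p_0)=1$, and choose a Hermitian metric on $M$. For $\lambda=\ee(\tau)$ small, let
\begin{align*}
 Q=\{(p,v,v'):v\in M_p,\ v'\in M_{G(p)}^{-1},\ vv'=\lambda\varphi(p),\ |v|\leq1,\ |v'|\leq1\}.
\end{align*}
Identify a point $(p,v,v')$ with $|v'|=1$ with the point over $G(p)$ whose $v$-coordinate is $1/v'$. The result is a compact complex threefold $Y_\tau$. The vector field $v\partial_v-v'\partial_{v'}$ descends to it and vanishes along a curve $D\simeq\Gamma$. The annulus over $p_0$ closes up to an elliptic curve $C$. The curves $G^j(\Gamma)$ are distinct because no root of $\Sigma$ is a root of unity. Hence $Y_\tau$ has algebraic dimension zero by \cite[Corollary~3.3]{K3}. In that paper $\lambda$ is positive, but its argument can be absorbed into $\varphi$.

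Near $C$, write $1/v=\ee(u)$ in a local frame. The identification becomes
\begin{align*}
 F(p,u)=\Bigl(G(p),\,u+\tau+\frac{\log\varphi(p)}{2\pi i}\Bigr).
\end{align*}
By Lemma~\ref{k3}, $\alpha^i\beta^j=1$ exactly when $i=j\in42\ZZ$. We apply the Poincar\'e--Dulac procedure to the coordinates $(x,y)$ on $S$, and add a polynomial in $x,y$ to $u$. For any $k$, this gives coordinates independent of $\tau$ in which
\begin{align}\label{normal}
 F\equiv\bigl(\alpha x(1+h_1),\ \beta y(1+h_2),\ u+\tau+h_3\bigr)\bmod(x,y)^k,
\end{align}
with each $h_j$ divisible by $(xy)^{42}$. The global vector field is a constant multiple of $\partial_u$.

Fix $a$ with $\ee(a)=\alpha$, so that $\Imag a>0$. For an integer $N\geq1$, set
\begin{align}\label{sigma}
 \kappa=\frac{23}{42},\qquad\sigma=(42N+41)\kappa,\qquad b=\sigma-a.
\end{align}
Then $\ee(\sigma)=\delta$, $\ee(b)=\beta$, and $\ell_1+\ell_2=\sigma$ for every $\tau$. For a large constant $T$, the set
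\begin{align*}
 \Omega=\{\tau:\Imag\tau>T,\ 0<\ell_1<\sigma\}
\end{align*}
is convex, since $\ell_1=\Real a-\Imag a\cdot\Real\tau/\Imag\tau$. For $\tau\in\Omega$ we always take $k$ with $k\min(\ell_1,\ell_2)\geq\sigma+10$. Then \eqref{normal} is an adapted chart.

For every large integer $d$, the point $\tau_d=da-\kappa$ lies in $\Omega$. At this point
\begin{align}\label{weights}
 \ell_1=\kappa/d,\qquad\ell_2=q\ell_1,\qquad q=d(42N+41)-1.
\end{align}
For $1\leq i\leq N$ and $c\in\CC^N$, put
\begin{align*}
 n_i=42i-1,\qquad m_i=x^{dn_i-1}\ee(-n_iu),\qquad y_c=y-\sum c_im_i.
\end{align*}
Since $n_i\kappa\equiv\sigma\bmod\ZZ$, equation~\eqref{normal} with $\tau=\tau_d+\epsilon$ gives
\begin{align}\label{key}
 y_c\circ F\equiv\beta\Bigl(y-\sum c_i\,\ee(-n_i\epsilon)\,m_i\Bigr)
 \mod (xy)^{42}\,(y,x^{dn-1})+(x,y)^k.
\end{align}
Here $n=41$ always works, and so does any $n\geq41$ such that $c_i=0$ whenever $n_i<n$.

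\begin{lemma}\label{jetchart}
If $\tau=\tau_d$ and $N\leq40$, then $(x,y_c,u)$ is an adapted chart for every $c\in\CC^N$.
\end{lemma}

\begin{proof}
Define the ideals $I_\mu$ using $x$ and $y_c$. Then $y$ and $x^{41d-1}$ lie in $I_{41\kappa-\ell_1}$, so $(xy)^{42}\in I_{42\cdot41\kappa}\subset I_{10}$. Also $(x,y)^k\subset I_{\sigma+10}$. This proves \eqref{adapt} for the first and third components. The second follows from \eqref{key} with $\epsilon=0$, because
\begin{align*}
 43\cdot41\kappa-\ell_1=\ell_2+23(41-N)\geq\ell_2+10.
\end{align*}
\end{proof}

Let $X_{d,c}$ be the Hopf transformation of $Y_{\tau_d}$ in this chart. The threefold $X_{d,0}$ is defined for all $N$.

\subsection{Threefolds of torus type}\label{torustype}

Fix $d\geq2$, and put $g(t)=2i+t^d$. Choose distinct points $p_1,p_2$ where $g=1$, and a point $p_3$ where $g=-1$. Set
\begin{gather*}
 A_0=\begin{pmatrix}1&i\\g&-ig\end{pmatrix},\qquad
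 B_0=i\begin{pmatrix}g&ig\\1&-i\end{pmatrix},\\
 L(t)=\frac1{2\pi i}\diag\Bigl(\log\frac{t-p_1}{t-p_3},\ \log\frac{t-p_2}{t-p_3}\Bigr).
\end{gather*}
The matrix $A_0^{-1}B_0$ is conjugate to $\diag(ig,i/g)$. Consider pairs $(A,B)$ of $2\times2$ matrices of polynomials of degree at most $d$. Their columns are sections of $E=\cO_{\PP^1}(d)^{\oplus2}$. Let $\cP$ be a small slice through $(A_0,B_0)$ for left multiplication by $GL_2(\CC)$. It has dimension $8d+4$.

For $\rho=(A,B)\in\cP$ and a positive integer $s$, let $e_1,e_2$ be the columns of $A$, and let $v_1,v_2$ be the columns of $sB+AL$. Their integral span $\Lambda_t\subset E_t$ does not depend on the branch of $L$. Where $A$ is invertible, the period matrix in the frame $e_1,e_2$ is $(I,Z)$, with
\begin{align}\label{period}
 Z=sA^{-1}B+L.
\end{align}

\begin{lemma}\label{lattice}
If $\cP$ is small, then for all large $s$ the group $\Lambda_t$ is a lattice for every $t\in\PP^1\setminus\{p_1,p_2,p_3\}$.
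\end{lemma}

\begin{proof}
For $m,n\in\RR^2=\CC$, we have
\begin{align}\label{twistor}
 A_0m+B_0n=(m+ign,\ g\bar m+i\bar n).
\end{align}
This vanishes only for $m=n=0$, and the same is true at infinity in a frame of $E$. Outside fixed small discs about the $p_j$, the matrix $\Imag L$ is bounded, and $\Real L$ does not affect the real span. Compactness proves the assertion there.

On the discs about $p_1$ and $p_2$, the matrix $\Imag(A^{-1}B)$ is close to $I$, and the diagonal matrix $\Imag L$ is bounded below. On the disc about $p_3$, the first is close to $-I$ and the second is bounded above. In both cases $\Imag Z$ is diagonally dominant for large $s$, and hence invertible.
\end{proof}

Exponentiate the columns of $Z$, using $-Z$ at $p_3$. Their orders of vanishing are $(1,0),(0,0)$ at $p_1$, then $(0,0),(0,1)$ at $p_2$, and $(1,0),(0,1)$ at $p_3$. Moreover $|\ee(Z_{22})|<1$ at $p_1$ and $|\ee(Z_{11})|<1$ at $p_2$. We can therefore insert the Mumford fillings of \cite[Proposition~3.1]{Via} and \cite[Propositions~2.7--2.8]{Wang}. We need the following properties from those references.

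The total spaces are smooth, and the zero section extends. The central fibers $W_j$ are reduced with normal crossings. For $j=1,2$, the fiber is a ruled surface over an elliptic curve with two sections identified. The fiber $W_3$ is a del Pezzo surface of degree six with opposite sides of its hexagon identified. The Euler characteristics are $0,0,2$. Specialization identifies $H^*(W_j,\ZZ)$ with the monodromy invariants in the cohomology of a nearby fiber. It is surjective on fundamental groups, with kernel the group $K_j$ of vanishing cycles. Here
\begin{align}\label{van}
 K_1=\ZZ e_1,\qquad K_2=\ZZ e_2,\qquad K_3=\ZZ e_1\oplus\ZZ e_2.
\end{align}

Finally, cut out the part of the family over a disc about infinity, and glue it back by translation by $(v_1+v_2)\log t/2\pi i$. We obtain compact threefolds $f:Y_\rho\to\PP^1$ which vary holomorphically with $\rho$.

Fix a branch of $L$ near $t=0$, and put
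\begin{align*}
 P_\rho(t)=\det\bigl(A^{-1}B+s^{-1}L+2I\bigr).
\end{align*}

\begin{lemma}\label{subm}
If $\cP$ is small and $s$ is large, the map $\rho\mapsto P_\rho\bmod t^d$ is a submersion from $\cP$ onto a neighborhood of zero in $\CC[t]/(t^d)$.
\end{lemma}

\begin{proof}
The map depends holomorphically on $s^{-1}$. At $s^{-1}=0$ and $\rho=(A_0,B_0)$, the determinant is $(2+ig)(2+i/g)$, which is divisible by $t^d$. As a function of $g$, it has a simple zero at $2i$. Varying the coefficients of $g$ therefore produces every first-order change modulo $t^d$. The implicit function theorem gives the result.
\end{proof}

Fix such an $s$, and choose $\rho_0$ with $P_{\rho_0}(0)=0$. The periods $\gamma_j=v_j+2se_j$ span a primitive sublattice, and their determinant is $s^2P_\rho$. For $(t,\rho)$ near $(0,\rho_0)$, choose linear coordinates $(x,u)$ on $E_t$ in which $\gamma_1=(0,1)$ and $\gamma_2=(P_\rho(t),\tau_\rho(t))$. After changing the signs of $\gamma_2$ and $x$ if necessary, $\tau=\tau_{\rho_0}(0)$ has positive imaginary part.

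Write $y=t$. Then $x=y=0$ defines an elliptic curve $C\subset Y_{\rho_0}$. A neighborhood of it, and the deformations of this neighborhood, are described by
\begin{align}\label{shear}
 F_\rho(x,y,u)=\bigl(x+P_\rho(y),\ y,\ u+\tau_\rho(y)\bigr).
\end{align}
For an integer $q\geq2$, take $a=\ell_1=10$ and $b=\ell_2=10q$. Since $y\in I_{20}$, the map $F_{\rho_0}$ satisfies \eqref{adapt}. Let $X'_q$ be the resulting Hopf transformation.

\section{Identification with \texorpdfstring{$S^6$}{S6}}\label{top}

All homology groups in this section have integer coefficients.

\begin{lemma}\label{criterion}
In the setting of Proposition~\ref{surgery}, suppose that $\pi_1(Y)$ is infinite cyclic, generated by the loop in $C$ from $u=0$ to $u=\tau$. Suppose also that $[C]$ generates $H_2(Y)$ and that $\et(Y)=2$. Then $X$ is diffeomorphic to the standard $S^6$.
\end{lemma}

\begin{proof}
The complement $U=Y\setminus C$ has the same $\pi_1$ and $H_2$ as $Y$. By \eqref{zw}, the meridian of $H$ is homotopic to the given loop, so $X$ is simply connected. The Thom isomorphism gives an exact sequence
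\begin{align*}
 H_1(H)\longrightarrow H_2(U)\longrightarrow H_2(X)\longrightarrow H_0(H)\longrightarrow H_1(U).
\end{align*}
The last map is injective. The first sends a generator to the torus of normal circles above it. The fundamental group of this torus maps isomorphically to $\pi_1(W\setminus H)=\pi_1(C)$, so its class is $\pm[C]$. Hence $H_2(X)=0$.

By duality, $H_3(X)$ is free of rank $2-\et(X)=2-\et(Y)=0$. So $X$ is a homotopy sphere, and there are no exotic six-spheres \cite{KM}.
\end{proof}

\begin{proposition}\label{sphere}
The threefolds $X_{d,c}$ and $X'_q$ are diffeomorphic to the standard $S^6$.
\end{proposition}

\begin{proof}
We verify the hypotheses of Lemma~\ref{criterion}.

\emph{K3 type.} The circle action gives $\et(Y)=\et(D)=2$. The class $c_1(M)$ is primitive because $[\Gamma]$ is. Hence the circle bundle $Q_0=\{|v|=1\}$ is simply connected, and projection identifies $H_2(Q_0)$ with $\ker c_1(M)\subset H_2(S)$.

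The function $|v|^2-|v'|^2$ is Morse--Bott with critical set $D$. Thus $Q$ retracts onto the union of $Q_0$ and the disc bundle of $M|_\Gamma$. The homology of the full disc bundle relative to this union is $H_{*-2}(S,\Gamma)$, which vanishes in degrees at most three. It follows that $Q$ is simply connected and $H_2(Q)=H_2(S)$. So $\pi_1(Y)$ is infinite cyclic with the required generator, and Mayer--Vietoris gives
\begin{align*}
 H_2(Y)=H_2(S)/(1-G_*^{-1})\ker c_1(M).
\end{align*}

The circle over $p_0$ bounds a chain in $Q_0$ which projects to a cycle $z$ with $c_1(M)(z)=\pm1$. Cap both ends of the annulus over $p_0$ with this chain. This shows that $[C]$ is represented by $\pm(1-G_*^{-1})z$. It generates because $1-G_*^{-1}$ is invertible.

\emph{Torus type.} Summing over the singular fibers gives $\et(Y)=2$. Let $Y'$ be the part of $Y$ over a large disc, and let $Y_t$ be a smooth fiber with first homology $\Lambda$. By \eqref{van}, $\pi_1(Y')=\ZZ v_1\oplus\ZZ v_2$. Since the zero section extends over the disc, the gluing at infinity adds the relation $v_1+v_2=0$. Hence $\gamma_2$ generates $\pi_1(Y)=\ZZ$. The same relation shows that $H_2(Y,Y')=\ZZ$ injects into $H_1(Y')$, so $H_2(Y')\to H_2(Y)$ is onto.

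Up to homotopy, $Y'$ is the union of the mapping cylinders of the three specializations $Y_t\to W_j$. These are surjective on homology, since the invariants form primitive sublattices of the cohomology. We obtain an exact sequence
\begin{align*}
 H_2(Y_t)\longrightarrow H_2(Y')\longrightarrow K_1\oplus K_2\oplus K_3\longrightarrow\Lambda.
\end{align*}
For $\gamma\in\Lambda$, let $T_\gamma$ be the torus swept out by $\gamma$ along the boundary of the zero section. Its image in $K_j$ is the variation of $\gamma$ around $p_j$. Up to sign, $T_{v_1}$ and $T_{v_2}$ map to $(e_1,0,-e_1)$ and $(0,e_2,-e_2)$, which span the kernel of the last map. The torus $T_{e_j}$ bounds in $Y'$, because $e_j$ generates a circle action which can be applied to the whole zero section.

In $Y$, the gluing at infinity gives $[T_\gamma]=\pm\gamma\wedge(v_1+v_2)$. So $H_2(Y)$ is a quotient of $\bigwedge^2\Lambda$ in which $e_j\wedge(v_1+v_2)=0$. The monodromies $v_j\mapsto v_j+e_j$ also kill $e_1\wedge e_2$, $e_1\wedge v_2$, and $e_2\wedge v_1$. Only $v_1\wedge v_2$ remains, and it equals $\pm\gamma_1\wedge\gamma_2=\pm[C]$.
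\end{proof}

\section{Deformations of a Hopf transformation}\label{comp}

In this section $\ell_2=q\ell_1$ for a positive integer $q$. Then $I_{\ell_1}=(x,y)$ and $I_{\ell_2}=(x^q,y)$, and these two ideals determine the whole filtration $I_\bullet$. The vector fields which preserve the filtration form a sheaf of Lie algebras $\cT\subset\Theta_Y$. Near $C$,
\begin{align}\label{T}
 \cT=(x,y)\,\partial_x\oplus(x^q,y)\,\partial_y\oplus\cO\,\partial_u.
\end{align}

\subsection{The comparison}

Let $R$ range over local Artin $\CC$-algebras, with maximal ideal $\fm$. For a sheaf of Lie algebras $\mathfrak g$, let $\Tors(\mathfrak g)(R)$ be the groupoid of torsors under $\exp(\mathfrak g\otimes\fm)$. The objects of $\Tors(\Theta_X)$ are the infinitesimal deformations of $X$.

We use two standard facts \cite{FMM,GM,Hinich}. If $\mathfrak g$ is resolved by a sheaf of differential graded Lie algebras with fine terms and global sections $\mathfrak L^\bullet$, then $\Tors(\mathfrak g)(R)$ is naturally equivalent to the groupoid of Maurer--Cartan elements of $\mathfrak L^\bullet\otimes\fm$. A quasi-isomorphism of nonnegatively graded differential graded Lie algebras induces an equivalence of these groupoids.

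\begin{proposition}\label{compare}
We have $H^j(X,\Theta_X)\simeq H^j(Y,\cT)$ for all $j$, and $\Tors(\Theta_X)\simeq\Tors(\cT)$.
\end{proposition}

\begin{proof}
We first replace $\Theta_X$ by $\Theta_X(-\log H)$. A line bundle on $H$ defined by a constant multiplier of absolute value greater than one has no nonzero section. This follows from Hartogs' theorem and the Taylor expansion at the origin of $\CC^2$. By \eqref{gamma}, the multipliers of $W$ and $K_H\otimes W^{-1}$ have absolute values $\varrho$ and $\varrho^{\ell_1+\ell_2-1}$. Both exceed one by \eqref{pos}. Serre duality and $\chi(H,W)=0$ now give $H^*(H,W)=0$. Hence $\Theta_X(-\log H)\to\Theta_X$ induces a quasi-isomorphism of Dolbeault algebras.

Let $\mathfrak L^j$ consist of the smooth vector-valued $(0,j)$-forms on $Y\setminus C=X\setminus H$ with the following property: in uniform charts near $C$, each derivative of the coefficients is bounded by a polynomial in $|\log r|$. This does not depend on the choice of uniform charts, and $\mathfrak L^\bullet$ is a differential graded Lie algebra. We show that it is the algebra of global sections of fine resolutions of both $\Theta_X(-\log H)$ and $\cT$.

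Consider a polydisc with coordinates $(z_1,z_2,w)$, and put $\zeta=-\log w\in\CC/2\pi i\ZZ$. Take the sheaves of vector-valued forms on $\{w\ne0\}$ whose coefficients in the coordinates $(z_1,z_2,\zeta)$, with all their derivatives, have polynomial growth in $\Real\zeta$ locally on the polydisc. These sheaves are fine. A holomorphic function with such growth extends across $w=0$, so the kernel of $\bar\partial$ in degree zero is $\Theta(-\log\{w=0\})$.

The function $1/(\pi(1-e^{-\zeta}))$ is a fundamental solution of $\partial/\partial\bar\zeta$ on the cylinder. It is bounded as $\Real\zeta\to+\infty$ and decays exponentially as $\Real\zeta\to-\infty$. Convolution with it is therefore defined on functions of polynomial growth supported in $\Real\zeta\geq0$. It preserves polynomial growth and commutes with all derivatives. Use this operator in $\zeta$ and the Cauchy transform in $z_1,z_2$. The usual proof of the Dolbeault lemma, by induction on the variables, then gives exactness in positive degrees. By \eqref{cyl}, this proves the assertion on $X$.

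On $Y$ the assertion is local. Let $\varpi:\widetilde Y\to Y$ be the blow-up of $C$ with weights $(1,q)$. It has the charts
\begin{align*}
 (x,y)=(t,t^qy_1),\qquad(x,y)=(tx_1,t^q),
\end{align*}
the second modulo a cyclic group of order $q$. By \eqref{metric}, $(y_1,u,\log t)$ and $(x_1,u,\log t)$ give uniform charts. After taking invariants, the preceding argument gives a fine resolution of the sheaf of logarithmic vector fields on $\widetilde Y$.

In both charts, this sheaf has the frame $t\partial_x,\ t^q\partial_y,\ \partial_u$. Its direct image is therefore \eqref{T}. For $k\geq0$, the higher direct images of $t^k\cO$ vanish, by the \v Cech complex of the two charts. Indeed, a Laurent monomial $x^iy^j$ with $i+qj\geq k$ has $i\geq0$ or $j\geq0$, and so extends to one of them. Thus the direct image under $\varpi$ of the resolution is a fine resolution of $\cT$. Its global sections are $\mathfrak L^\bullet$.
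\end{proof}

\subsection{Invariant jets}

An object of $\Tors(\cT)(R)$ is a deformation of $Y$ together with a filtration which is locally isomorphic to the trivial deformation of $I_\bullet$. By \eqref{T}, the fields $\partial_x$ and $x^j\partial_y$, for $0\leq j<q$, form a basis of $\Theta_Y/\cT$ over the functions of $u$. Induction on the length of $R$ now gives a normal form. In the adapted chart, every such filtration is the monomial filtration in unique coordinates
\begin{align}\label{form}
 x'=x-\xi(u),\qquad y'=y-\sum_{j=0}^{q-1}\eta_j(u)\,x'^j,
\end{align}
where $\xi$ and the $\eta_j$ are holomorphic near the annulus, with values in $\fm$.

Expand $\xi\partial_x+\sum\eta_jx^j\partial_y$ in the Fourier modes $\ee(nu)\partial_x$ and $\ee(nu)x^j\partial_y$. These modes are eigenvectors of $F_0$. We call a mode \emph{resonant} if its eigenvalue is one, and a filtration resonant if only such modes occur.

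Suppose that $Y$ has a semiuniversal family in which the neighborhood of $C$ is deformed by replacing $F$ with $F_\rho$. Let $\cZ(R)$ be the set of pairs consisting of an $R$-point $\rho$ of the base and an $F_\rho$-invariant filtration \eqref{form}.

\begin{lemma}\label{jets}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map from $\cZ$ to the deformation functor of $X$ is smooth. Its kernel on tangent spaces is $H^0(Y,\Theta_Y)/H^0(Y,\cT)$.
\item If pullback by each $F_\rho$ takes resonant filtrations to resonant filtrations, then every filtration in $\cZ$ is resonant.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{compare}, we may work with filtered deformations of $Y$. Suppose that the deformation given by an element of $\cZ(R)$ extends over a small extension of $R$. By versality, the underlying deformation of $Y$ comes from an extension of $\rho$, compatibly with the given identification over $R$. Transporting the filtration proves smoothness. A tangent vector is in the kernel exactly when $\rho$ is constant and the filtration is obtained from the trivial one by a global vector field. This proves (a).

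For (b), take a nonzero ideal $J\subset\fm$ with $\fm J=0$, and assume the assertion modulo $J$. Let $\mathcal I$ be an invariant filtration, and let $\mathcal I_0$ be obtained from it by discarding the nonresonant modes. Their difference is a section $\vartheta$ of $(\Theta_Y/\cT)\otimes J$ over the annulus. Invariance gives
\begin{align*}
 \vartheta-F^*\vartheta=F_\rho^*\mathcal I_0-\mathcal I_0,
\end{align*}
and the right side is resonant. Give $\partial_x$ and $\partial_y$ the weights $-\ell_1$ and $-\ell_2$. By \eqref{adapt}, $F^*-F_0^*$ raises weights. If $\vartheta\ne0$, let $\vartheta_0$ be its part of lowest weight. Then $(1-F_0^*)\vartheta_0$ is resonant. It is also a nonzero sum of nonresonant modes, which is a contradiction.
\end{proof}

A formal germ which maps smoothly to the deformation functor is a product of the completion of $\Def(X)$ and a smooth factor. The dimension of this factor is that of the kernel on tangent spaces. Analytic germs with isomorphic completions are isomorphic \cite{Artin}. So it remains to compute $\cZ$ in our examples.

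\section{The Kuranishi spaces}\label{kur}

\subsection{Examples of K3 type}

\begin{lemma}\label{defk3}
For $\Imag\tau$ large, $H^0(Y_\tau,\Theta)=\CC\partial_u$, and the family $\{Y_\tau\}$ is semiuniversal.
\end{lemma}

\begin{proof}
Pull back $\Theta_S$ to $Q$ and glue it by $dG$. This gives a bundle $\cN$ on $Y=Y_\tau$. Near $D$, the projection to $S$ has the form $(v,v',z)\mapsto(vv',z)$. Its derivative gives an exact sequence
\begin{align}\label{four}
 0\longrightarrow\cO_Y\longrightarrow\Theta_Y\longrightarrow\cN\longrightarrow\cO_D(-2)\longrightarrow0.
\end{align}
The first map is the global vector field, and the last term is the normal bundle of $\Gamma$ in $S$.

Complete $\{vv'=\varphi\}$ to a conic bundle $\overline Q\to S$ by adding the sections $v=\infty$ and $v'=\infty$. After rescaling $v$, the threefold $Y_\tau$ is obtained by joining neighborhoods of these sections by the equation $(1/v)(1/v')=\lambda$. Thus the family extends to a proper flat family over a disc in the $\lambda$-plane. Its fiber $Y_*$ at $\lambda=0$ is $\overline Q$ with the two sections identified by $G$, and $\cN$ extends over the total space.

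Pullback to $\overline Q$ preserves the cohomology of vector bundles on $S$. The normalization sequence therefore gives
\begin{align*}
 \cdots\longrightarrow H^j(Y_*,\cN)\longrightarrow H^j(S,\Theta_S)\xrightarrow{\ 1-G^*\ }H^j(S,\Theta_S)\longrightarrow\cdots,
\end{align*}
and a similar sequence for $\cO$. The only nonzero cohomology group of $\Theta_S$ is $H^1=H^{1,1}\otimes(H^{2,0})^{-1}$. It has no invariant vector, because $\delta$ is a simple eigenvalue. Hence $H^*(Y_*,\cN)=0$, while $h^1(Y_*,\cO)=1$. Semicontinuity and \eqref{four} give $h^0(\Theta_Y)=1$ and $h^1(\Theta_Y)\leq1$ for small $\lambda$.

If $|\lambda|<|\alpha|$, the normal bundle of $C$ is a sum of two nontrivial line bundles of degree zero, and has no nonzero section. A trivial first-order deformation of $Y$ then induces the trivial deformation of $C$. Since $\tau$ is the period of $C$, its Kodaira--Spencer class is nonzero.
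\end{proof}

\begin{proposition}\label{kurk3}
The threefolds $X_{d,c}$ have algebraic dimension zero. If $N\leq40$, then
\begin{align*}
 \Def(X_{d,0})\simeq\{\epsilon c_1=\dots=\epsilon c_N=0\}\subset\CC^{N+1}.
\end{align*}
If $N\leq40$ and $c\ne0$, then $H^0(X_{d,c},\Theta)=0$ and $\Def(X_{d,c})$ is smooth of dimension $N-1$. For arbitrary $N$, we have $\dim\Def(X_{d,0})\geq N/2$.
\end{proposition}

\begin{proof}
A meromorphic function on $Y\setminus C$ extends across $C$ by Levi's theorem, and is therefore constant.

We determine the resonant modes at $\tau_d=da-\kappa$. The mode $\ee(-nu)\partial_x$ is never resonant, since $a+n\tau_d$ has nonzero imaginary part for $d\geq2$. The mode $\ee(-nu)x^j\partial_y$ is resonant exactly when
\begin{align*}
 ja-n\tau_d-b=(j+1-nd)a+n\kappa-\sigma
\end{align*}
is an integer. This means $j=nd-1$ and $n\equiv41\bmod42$. In the range $0\leq j<q$, the resonant modes are thus $m_1\partial_y,\dots,m_N\partial_y$. The resonant filtrations are those defined by $x$ and $y_{c'}$, where $c'\in R^N$ reduces to $c$.

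Modulo $y_{c'}$, the error in \eqref{key} lies in the ideal $(x^{43dn-1},x^k)$, and $k>q$. By \eqref{weights}, it vanishes modulo $x^q$ provided that
\begin{align}\label{range}
 43n\geq42N+41.
\end{align}
For $N\leq40$ this holds with $n=41$. Pullback by the gluing map for $\tau_d+\epsilon$ then preserves the resonant filtrations, and multiplies $c_i'$ by $\ee(-n_i\epsilon)$. By Lemma~\ref{jets}(b), $\cZ$ is the completion of $\{\epsilon c_1'=\dots=\epsilon c_N'=0\}$ at $(0,c)$. For $c\ne0$ it is smooth of dimension $N$.

The global vector field lies in $\cT$ exactly when $\sum c_im_i$ is independent of $u$, that is, when $c=0$. Proposition~\ref{compare} and Lemma~\ref{jets}(a) now give the assertions for $N\leq40$.

For arbitrary $N$, take $c=0$, $\epsilon=0$, and $c_i'=0$ for $i\leq N/2$. We may then use $n=21N+20$, which satisfies \eqref{range}. These filtrations are therefore invariant. They form a smooth formal family of dimension at least $N/2$, with injective Kodaira--Spencer map by Lemma~\ref{jets}(a).
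\end{proof}

\begin{corollary}\label{rigid}
For $N=1$, the threefolds $X_{d,1}$ have $H^0(\Theta)=H^1(\Theta)=0$. They lie in one deformation class and represent infinitely many biholomorphism classes.
\end{corollary}

\begin{proof}
The vanishing follows from Proposition~\ref{kurk3}. We now apply the last assertion of Proposition~\ref{surgery} three times. Varying $c$ joins $X_{d,1}$ to $X_{d,0}$. Increasing $k$ in \eqref{normal} changes the coordinates only by terms of order at least $k$, so linear interpolation joins the corresponding adapted charts. Finally, for large $k$, varying $\tau$ near the segment from $\tau_d$ to $\tau_{d'}$ in $\Omega$ joins $X_{d,0}$ to $X_{d',0}$.

A biholomorphism of Hopf surfaces lifts to $\CC^2$ and conjugates the contractions. So the ratio $\ell_2/\ell_1=83d-1$ is an invariant of $H\subset X_{d,1}$. A compact manifold of algebraic dimension zero contains only finitely many irreducible hypersurfaces \cite{Kr}. Hence each biholomorphism class occurs for only finitely many $d$.
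\end{proof}

\subsection{Examples of torus type}

\begin{lemma}\label{deftorus}
We have $H^0(Y_\rho,\Theta)=H^0(\PP^1,E)$, and the family $\{Y_\rho\}_{\rho\in\cP}$ is semiuniversal.
\end{lemma}

\begin{proof}
Write $Y=Y_\rho$, and let $\cK$ be the kernel of $(A,sB):\cO^4\to E$. At $(A_0,B_0)$, equation~\eqref{twistor} expresses this map as a sum of two surjections $\cO^2\to\cO(d)$. Hence $\cK\simeq\cO(-d)^2$ there, and also for nearby $\rho$.

We claim that $R^1f_*\cO_Y\simeq\cK^*$. Away from the $p_j$, the bundle $\Lambda\otimes\cO$ has the single-valued frame $e_1,e_2,v_1-L_{11}e_1,v_2-L_{22}e_2$. In this frame its map to $E$ is $(A,sB)$. So the claim follows there from $H^1(Y_t,\cO)=H^1(Y_t,\CC)/E_t^*$.

Near $p_j$, the invariant classes $\psi_1,\psi_2$ dual to $v_1,v_2$ form a frame of $\cK^*$. They also give a basis of $H^1(W_j,\cO)$. For $W_3$, the normalization sequence gives $H^1(W_3,\cO)=H^1(W_3,\CC)$, since all strata are rational. For $W_1$, it gives an exact sequence
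\begin{align*}
 0\longrightarrow\CC\psi_1\longrightarrow H^1(W_1,\cO)\longrightarrow H^1(\widetilde W_1,\cO)=\CC.
\end{align*}
The class $\psi_2$ has nonzero image, because it comes from a nonzero real class on the elliptic base of the normalization $\widetilde W_1$. The case of $W_2$ is symmetric. Grauert's base change theorem proves the claim.

The kernel of $df:\Theta_Y\to f^*\Theta_{\PP^1}$ is $f^*E$; near $W_j$ it is generated by the two toric vector fields. The cokernel is the restriction of $f^*\Theta_{\PP^1}$ to the singular loci of the three $W_j$, each of which is reduced and connected. A vector field on $\PP^1$ is determined by its values at three points, and these values are arbitrary. Hence $H^0(\im df)=0$, and $H^1(\im df)$ injects into
\begin{align*}
 H^1(Y,f^*\Theta_{\PP^1})=H^0(\PP^1,\cK^*\otimes\Theta_{\PP^1}).
\end{align*}

The image of $H^1(Y,\Theta_Y)$ in this group is zero. To see this, restrict to a smooth fiber $Y_t$. The image lies in the kernel of the connecting map $H^1(Y_t,\cO)\to H^2(Y_t,\Theta_{Y_t})$. This map is cup product with the Kodaira--Spencer class
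\begin{align*}
 dZ/dt\in H^1(Y_t,\cO)\otimes E_t,
\end{align*}
and it is injective when the matrix $dZ/dt$ is invertible. By \eqref{period}, that holds for $t$ near $p_3$. A section of $\cK^*\otimes\Theta_{\PP^1}$ which vanishes there vanishes everywhere.

It follows that $H^j(Y,\Theta_Y)=H^j(Y,f^*E)$ for $j=0,1$. In particular, $H^1(Y,\Theta_Y)=H^0(\cK^*\otimes E)$ has dimension $8d+4=\dim\cP$. The Kodaira--Spencer map sends a tangent vector of $\cP$ to the variation of $\cK\subset\cO^4$, as one sees on the smooth fibers. It is injective because $\operatorname{End}(E)=\mathfrak{gl}_2(\CC)$, and hence bijective.
\end{proof}

\begin{proposition}\label{kurtorus}
Write $\eta(x)=\eta_1x+\dots+\eta_{q-1}x^{q-1}$. Then $\Def(X_q')$ is the germ at $(\rho_0,0,0)$ of the space of triples $(\rho,\eta_0,\eta)$ satisfying
\begin{align}\label{eqs}
 P_\rho(\eta_0)=0,\qquad P_\rho(\eta_0+\eta(x))\,\eta'(x)\equiv0\bmod x^q.
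\end{align}
\end{proposition}

\begin{proof}
Since $a$ and $b$ are integers, a filtration \eqref{form} is resonant exactly when its coefficients are constant in $u$. The maps \eqref{shear} preserve this property, so Lemma~\ref{jets}(b) applies. The ideal $(x',y')=(x-\xi,y-\eta_0)$ is invariant exactly when $P_\rho(\eta_0)=0$.

Assume this, and put $z=y-\eta_0$ and $p(z)=P_\rho(\eta_0+z)$. On functions of $x'$ and $z$, the map $F_\rho$ acts as the exponential of $p(z)\partial_{x'}$. This derivation is nilpotent modulo $(x',z)^q$, and the ideal $(x'^q,z-\eta(x'))$ contains $(x',z)^q$. So that ideal is $F_\rho$-invariant exactly when the derivation preserves it. This is the second condition in \eqref{eqs}. Thus $\cZ$ is the product of the completion of \eqref{eqs} with the formal $\xi$-line.

By Lemma~\ref{deftorus}, a global vector field has the form $h_1(y)\partial_x+h_2(y)\partial_u$ near $C$. Its class modulo $\cT$ is $h_1(0)\partial_x$, and $h_1(0)$ is arbitrary because $E$ is globally generated. Hence the kernel in Lemma~\ref{jets}(a) is the $\xi$-direction, and the slice $\xi=0$ is the Kuranishi space.
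\end{proof}

\begin{corollary}\label{alln}
Take $d=2$, and use Lemma~\ref{subm} to choose $\rho_0$ so that $P_{\rho_0}$ has a simple zero at $0$. Then
\begin{align}\label{square}
 \Def(X'_q)\simeq\CC^{20}\times\{\eta:\eta(x)^2\equiv0\bmod x^{q+1}\}.
\end{align}
If $q=2j-1$ with $j\geq2$, some small deformation of $X'_q$ has a smooth Kuranishi space of dimension $19+j$.
\end{corollary}

\begin{proof}
The first equation in \eqref{eqs} determines $\eta_0$ as a function of $\rho$, and $p(z)$ is $z$ times a unit. The second equation becomes $\eta\eta'\equiv0\bmod x^q$, which gives \eqref{square}.

For $q=2j-1$, the second factor is supported on $\{\eta_1=\dots=\eta_{j-1}=0\}$, which has dimension $j-1$. At a point with $\eta_j\ne0$, the linearized equation $\eta\dot\eta\equiv0\bmod x^{2j}$ says that $\dot\eta\equiv0\bmod x^j$. So \eqref{square} is smooth of dimension $19+j$ at such points. It remains to prove that the Kodaira--Spencer map is bijective there.

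Write $X=X_q'$. Over any point of $\cZ(R)$, a section of $E\otimes R$ with $h_1(\eta_0)=0$ preserves the filtration, because $h_1(\eta_0+\eta)\eta'$ is a multiple of $\eta\eta'$. Every element of $H^0(Y,\cT)$ lifts to such a section. By Proposition~\ref{compare}, every vector field on $X$ extends to every infinitesimal deformation. By the theorem on formal functions, it extends to the Kuranishi family. Hence $h^0(\Theta)$ is constant on the fibers near the origin.

Recall that $\Def(X)$ is the space of small Maurer--Cartan forms $\theta$ with $\bar\partial^*\theta=0$ \cite{Douady,Ku}. Its tangent space at $\theta$ is $\ker\bar\partial_\theta\cap\ker\bar\partial^*$, where $\bar\partial_\theta$ is the deformed differential, which computes $H^*(X_\theta,\Theta)$. For small $\theta$, as for $\theta=0$, the operator $\bar\partial^*\bar\partial_\theta$ maps vector fields onto $\im\bar\partial^*$, with kernel of dimension $h^0(X,\Theta)$. Its surjectivity makes the Kodaira--Spencer map at $\theta$ surjective. Its kernel contains $H^0(X_\theta,\Theta)$, and equals it by the preceding paragraph. This makes the Kodaira--Spencer map injective.
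\end{proof}

\begin{corollary}\label{many}
Take $d=q$, and use Lemma~\ref{subm} to choose $\rho_0$ with $P_{\rho_0}\equiv0\bmod t^q$. Then $\Def(X'_q)$ is the germ in the last row of \eqref{table}. For $q=4^m-1$, it has at least $m$ irreducible components of pairwise different dimensions.
\end{corollary}

\begin{proof}
The equations \eqref{eqs} depend on $(\rho,\eta_0)$ only through $P_\rho(\eta_0+z)\bmod z^q$. By Lemma~\ref{subm}, this is a submersion to $\CC^q$, with fibers of dimension $7q+5$. This proves the first assertion.

Assign order $q$ to the zero polynomial. Then $p(\eta)\eta'\equiv0\bmod x^q$ holds exactly when $(\ord p+1)\ord\eta\geq q+1$. The solution set is therefore the union of the linear spaces
\begin{align*}
 \{\ord p\geq i-1,\ \ord\eta\geq j\},\qquad2\leq i\leq q+1,\quad1\leq j\leq q,\quad ij\geq q+1.
\end{align*}
Such a space has dimension $2q+1-i-j$, and it is a component if $ij=q+1$. For $q+1=4^m$, the choices $j=1,2,4,\dots,2^m$ give different values of $i+j$.
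\end{proof}

\begin{remark}\label{sharp}
The argument of Lemma~\ref{deftorus} also applies to the threefold $X=X_{0,\lambda}$ of \cite{Via}, whose multiple fiber is $4B_*$. By \cite[Section~6.2]{Via}, $R^1f_*\cO_X$ is locally free, and $H^1(X,\cO)=\CC$ injects into $H^1(B_*,\cO)$. The critical scheme of $f$ has a fourth component $3B_*$, with $h^0(\cO_{3B_*})=1$. Hence $h^1(\Theta_X)\leq1+h^1(\ker df)$. Scalar multiplication in the line bundle used in \cite{Via} gives a trivial subbundle of $\ker df$. Since $K_X\simeq f^*\cO(-1)$, the quotient is $\cO(-B_*)$, whose first cohomology vanishes. So $h^1(\Theta_X)\leq2$, and \cite[Theorem~1.1(v)]{Via} shows that $\Def(X)$ is smooth of dimension exactly two.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{sphere} and Ehresmann's theorem, the threefolds $X_{d,c}$, $X'_q$, and their small deformations are diffeomorphic to $S^6$. Part (i) follows from Proposition~\ref{kurk3} for $n\leq39$ and from Corollary~\ref{alln} for $n\geq21$. Part (ii) is Corollary~\ref{rigid}. For (iii), take $N=1$ and $c=0$ in Proposition~\ref{kurk3}, and take $q=2$ in \eqref{square}. Part (iv) is Corollary~\ref{many}, and (v) follows from Proposition~\ref{kurk3}.
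\end{proof}

\end{document}
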